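\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{On exact thresholds regarding unit fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\xi=1.146\ldots$ be the positive root of $e^\xi=\xi+2$. We give an explicit set $\mc{E}$ of density zero such that every $A\subseteq[1,N]$ with
\[\sum_{n\in A\setminus\mc{E}}\frac1n\ge\frac{\log\log N}{\xi}+C\]
has a subset with reciprocal sum $1$. Only the value of the absolute constant $C$ can be improved. We also find the threshold for subsets of an arbitrary interval $[M,N]$. In short intervals it is a staircase: it tends to the integer $j$ when $\log(N/M)$ lies well between $(\log N)^{1-1/j}$ and $(\log N)^{1-1/(j+1)}$.
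\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $R(A)=\sum_{n\in A}1/n$, and call a set of positive integers \emph{free} if it has no finite subset $B$ with $R(B)=1$. The study of free sets goes back to questions of Erd\H{o}s and Graham \cite{EG80}. Croot \cite{Cro03} showed that the integers greater than $1$ are not a finite union of free sets, and Bloom \cite{Blo25} showed that free sets have density zero. For the largest reciprocal sum $\lambda(N)$ of a free subset of $[1,N]$, the best bounds that we know of in the literature are
\[(\log\log N)^2\ll\lambda(N)\le(\log N)^{4/5+o(1)}.\]
The lower bound is due to Pomerance (see \cite[Appendix~A]{Blo25}), and the upper bound is the main theorem of Liu and Sawhney \cite{LS26}.

Pomerance's example consists of large primes multiplied by very smooth cofactors. Our main result determines, up to an additive constant, how much a free set can contain apart from integers of roughly this shape. Let $P_1(n)\ge P_2(n)\ge\cdots$ be the prime factors of $n$ with multiplicity, with $P_j(n)=1$ if there are fewer than $j$. Let $\mc{E}$ consist of the positive integers $n<16$ and those $n\ge16$ for which
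\begin{gather*}
P_2(n)\le(\log n)(\log\log n)^{600},\\
\text{or both}\quad P_2(n)\le(\log n)^{600}\quad\text{and}\quad P_3(n)\le(\log\log n)^{600}.
\end{gather*}
Let $\xi=1.14619\ldots$ be the positive solution of $e^\xi-1-\xi=1$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $N\ge3$, every $A\subseteq[1,N]$ with
\[\sum_{n\in A\setminus\mc{E}}\frac1n\ge\frac{\log\log N}{\xi}+C\]
has a subset with reciprocal sum $1$. On the other hand, there is a free set $A\subseteq[1,N]\setminus\mc{E}$ with $R(A)\ge\xi^{-1}\log\log N-C$.
\end{theorem}

\begin{remark}
The proof of the first assertion applies to any finite set $A$, with $\log\log N$ replaced by the reciprocal sum of the primes dividing some element of $A$.
\end{remark}

The set $\mc{E}$ has density zero, and almost all of its reciprocal sum comes from one free set. Let $H(z)$ be the least common multiple of the positive integers up to $z$. For a sufficiently large absolute constant $p_0$, put
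\[H_p=H\big((1-(\log\log p)^{-2})\log p\big),\qquad \mc{F}=\{ps:\ p\ge p_0\text{ prime},\ s\mid H_p\}.\]
Theorem~\ref{thm:main} implies that this enlargement of Pomerance's example nearly contains every free set. Here and below, $\gamma$ is Euler's constant.

\begin{theorem}\label{thm:stability}
The set $\mc{F}$ is free. For large $N$, every free $A\subseteq[1,N]$ satisfies
\[R(A\setminus\mc{F})\ll(\log\log N)(\log\log\log N).\]
Moreover, for an absolute constant $C$,
\[-C\le\lambda(N)-\frac{e^\gamma}{2}(\log\log N)^2\le C(\log\log N)(\log\log\log N).\]
\end{theorem}

Thus, for every $S\subseteq[1,N]$, the largest reciprocal sum of a free subset of $S$ is $R(S\cap\mc{F})$, up to an error $(\log\log N)^{1+o(1)}$. Since $\mc{F}\subseteq\mc{E}$, Theorem~\ref{thm:main} shows that this error cannot be made $o(\log\log N)$.

The arguments of \cite{Cro03,Blo25,LS26} all locate their solution in a short range $[M,N]$. We therefore consider the largest reciprocal sum $\lambda(M,N)$ of a free subset of $[M,N]$. Throughout the paper we write
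\[L=\log\log N,\qquad\eta=\log\log N-\log\log M,\qquad\Pi(M,N)=\frac{e^\gamma}{2}\big((\log\log N)^2-(\log\log M)^2\big).\]

\begin{theorem}\label{thm:interval}
As $N\to\infty$, uniformly for $3\le M\le N/3$,
\[\lambda(M,N)=(1+o(1))\bigg(\Pi(M,N)+\frac{L}{\log(2L/\eta)}\bigg)+O(1).\]
\end{theorem}

The first term comes from $\mc{F}$. The second counts how many pairwise coprime sets of reciprocal sum just below $1$ fit in $[M,N]$, and it dominates when $\eta=o(1/\log L)$. Where this count is bounded, we can identify it.

\begin{theorem}\label{thm:staircase}
Fix an integer $j\ge1$. Suppose that $N\to\infty$ and that $M=M(N)$ satisfies
\[\frac{\log(N/M)}{(\log N)^{1-1/j}}\to\infty,\qquad\frac{\log(N/M)}{(\log N)^{1-1/(j+1)}}\to0.\]
Then $\lambda(M,N)\to j$.
\end{theorem}

For comparison, the proof of \cite[Theorem~1.1]{LS26} works with $\log(N/M)=(\log N)^{4/5}$ and needs reciprocal sum $(\log N)^{3/5+\eps}$ in that range. By Theorem~\ref{thm:staircase} and monotonicity in $M$, reciprocal sum $5+\eps$ suffices there. Similarly, $1+\eps$ suffices whenever $\log(N/M)=o(\sqrt{\log N})$. This extends \cite[Theorem~1.3]{LS26}, which corresponds to bounded $N/M$.

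\subsection{Previous work}

The Fourier analytic approach is due to Croot \cite{Cro03}, and was developed by Bloom \cite{Blo25} and by Liu and Sawhney \cite{LS26}. From \cite{LS26} we take the biased random subset, the treatment of the major arc, and the aim of representing all fractions allowed by the denominators. Adding $d$ disjoint representations of $1/d$, as we do in Section~\ref{sec:thm-main}, is a device from \cite{Blo25}.

Our minor arc argument is closest to that of Li \cite{Li26}, who built on work of Tang \cite{Tan26} on semiprime denominators. Li uses a chosen complete bipartite graph between small and large primes. He fixes the residues of a frequency at the small primes, shows that at most one residue at each large prime matters, and sums over the small primes trivially. We follow this scheme. The underlying count of divisors, which shows that modular inverses are well spread, already appears in Martin \cite{Mar00}; see also Korsky \cite{Kor26}. Here we must handle arbitrary graphs, with no control on the factorization of the large vertices, and with small primes barely exceeding $\log n$.

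Two further standard ideas are used. One is passing to an expander by maximizing a density, in the manner of Koml\'os and Szemer\'edi \cite{KS94}. The other is inserting a logarithm to count integers with restricted prime factors, as in Halberstam and Richert \cite{HR79}.

\subsection{Proof outline}

Let $Q(B)$ be the least common multiple of a finite set $B$. We say that $B$ is \emph{$\theta$-complete} if every $x\in Q(B)^{-1}\mb{Z}$ with $\theta\le x\le R(B)-\theta$ equals $R(B')$ for some $B'\subseteq B$. Note that
\begin{equation}\label{eq:free-complete}
\text{if $B$ is free and $\theta$-complete with $\theta\le1$, then $R(B)<1+\theta$.}
\end{equation}

\subsubsection{Proof of main proposition}
We write each $n\notin\mc{E}$ as $um$, where $m=P_2(n)$ or $m=P_2(n)P_3(n)$, and view $n$ as an edge joining $u$ to $m$. Proposition~\ref{prop:box} shows that a graph of this kind which is not too sparse contains a complete set with a small margin $\theta$. Repeated application covers any finite set of large integers outside $\mc{E}$ by complete sets, apart from a part of reciprocal sum $o(1)$.

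Two complete sets which share a large prime have a complete union. We glue sets together for as long as we can. In a free set, \eqref{eq:free-complete} then shows that the final parts have reciprocal sum at most about $1$, and they use disjoint sets of large primes. This is Proposition~\ref{prop:main}.

\subsubsection{Proof of various consequences}
The parts must share out the primes up to $N$, whose reciprocal sum is $L+O(1)$. A part which uses primes of reciprocal sum $x$ has reciprocal sum at most about $\min(1,e^x-1-x)$. The most efficient choice is $x=\xi$, which gives Theorem~\ref{thm:main}. In a short range the bound becomes $\min(1,O(\eta e^x))$, which leads to Theorems~\ref{thm:interval} and~\ref{thm:staircase}.

Two questions remain open. First, we do not determine the limiting behavior of $\lambda(M,N)$ in the windows $\log(N/M)\asymp(\log N)^{1-1/j}$, $j\ge2$, between the steps. Second, we do not know whether $\lambda(N)-\frac{e^\gamma}{2}L^2$ is bounded above. The difficulty lies in $\mc{E}\setminus\mc{F}$. For example, we cannot show that for most primes $p$, every dense set of primes of size $(\log p)^{1.1}$ has a nonempty subset whose inverses sum to zero modulo $p$.

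\subsection{Notation}

We put $e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\mb{Z}$. In a fraction $a\bar m/u$, the symbol $\bar m$ denotes the inverse of $m$ modulo $u$. The letters $p,r,v$ always denote primes. An integer is $z$-smooth if all its prime factors are at most $z$, and $\sigma(s)$ is the sum of the divisors of $s$. Intervals are identified with the integers they contain when this is clear from context.

For a finite set of primes $\mc{P}$, let $\gen{\mc{P}}$ be the set of positive integers with all prime factors in $\mc{P}$, and let $w(\mc{P})=\sum_{p\in\mc{P}}\log\frac{p}{p-1}$. Then
\begin{equation}\label{eq:euler}
R(\gen{\mc{P}})=e^{w(\mc{P})},\qquad\sum_{m\in\gen{\mc{P}}}\frac{\log m}{m}=e^{w(\mc{P})}\sum_{p\in\mc{P}}\frac{\log p}{p-1}.
\end{equation}
Implied constants are absolute, except that they may depend on $\eps$ and $j$ once these have been fixed.

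\section{Various preliminaries}\label{sec:prelim}

\subsection{Number theoretic preliminaries}

We use the following classical estimates, usually without comment; see \cite[Chapters~2 and~6]{MV07}.

\begin{theorem}\label{thm:pnt}
For $z\ge3$ and an absolute constant $b$, we have
\begin{align*}
\sum_{p\le z}\frac1p&=\log\log z+b+O((\log z)^{-3}),&\sum_{p\le z}\frac{\log p}{p}&=\log z+O(1),\\
\prod_{p\le z}\frac{p}{p-1}&=e^\gamma\log z+O((\log z)^{-2}),&\log H(z)&=z+O(z(\log z)^{-3}).
\end{align*}
Furthermore $\prod_{p\le z}p\le4^z$, the interval $[z,2z)$ contains $\asymp z/\log z$ primes, and a positive integer $n$ has $n^{o(1)}$ divisors.
\end{theorem}

The least power of $p\le z$ not dividing $H(z)$ is at least $\max(z,p^2)$, and the reciprocals of these powers sum to $O(z^{-1/2})$. Therefore
\begin{equation}\label{eq:sigmaH}
\sum_{s\mid H(z)}\frac1s=e^\gamma\log z+O((\log z)^{-2}).
\end{equation}
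We also need Rankin's bound.

\begin{lemma}\label{lem:rankin}
For $z\ge10$ and $x\ge1$, the $z$-smooth integers exceeding $x$ have reciprocal sum $\ll x^{-1/\log z}\log z$.
\end{lemma}
\begin{proof}
With $\alpha=1/\log z$, the sum is at most $x^{-\alpha}\prod_{p\le z}(1-p^{\alpha-1})^{-1}$. Now use $p^\alpha=1+O(\alpha\log p)$.
\end{proof}

We next record the basic properties of $\mc{E}$ and $\mc{F}$. Clearly $\mc{F}\subseteq\mc{E}$.

\begin{lemma}\label{lem:F-free}
If $p\ge p_0$ and $S$ is a nonempty set of divisors of $H_p$, then $p$ divides the reduced denominator of $\sum_{s\in S}1/(ps)$. Consequently $\mc{F}$ is free.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:pnt} and \eqref{eq:sigmaH} give $\sigma(H_p)<p$ when $p_0$ is large. Hence the sum equals $a/(pH_p)$ with $0<a<p$. For a finite nonempty subset of $\mc{F}$, apply this to the largest prime dividing one of its elements.
\end{proof}

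\begin{lemma}\label{lem:sizes}
For large $N$ and $3\le M\le N/3$,
\[R(\mc{F}\cap[M,N])=\Pi(M,N)+O(1),\qquad R(\mc{E}\cap[M,N])\le\Pi(M,N)+O(\eta\log L).\]
\end{lemma}
\begin{proof}
Consider an interval $I$ with endpoints $T,T'$, where $T$ is large and $3\le T'/T\le9$. Put $y=\log T$, $\ell=\log y$ and $\Delta=\log\log T'-\ell\asymp1/y$.

For $s\le e^{\sqrt y}$ we have $\sum_{p:\,ps\in I}1/p=\Delta(1+O(y^{-1/2}))$. For every $s$ this sum is $O(1)$. By Lemma~\ref{lem:rankin}, the products $ps\in I$ in which $s>e^{\sqrt y}$ is $y^{601}$-smooth therefore have reciprocal sum $O(y^{-10})$. So any set $\mc{S}$ of $y^{601}$-smooth integers satisfies
\begin{equation}\label{eq:fibres}
\sum_{s\in\mc{S}}\ \sum_{p:\,ps\in I}\frac1{ps}=\Delta\big(R(\mc{S})+O(y^{-1/3})\big).
\end{equation}

If $n\in\mc{E}\cap I$, then $n/P_1(n)$ is either $y\ell^{601}$-smooth, or is the product of a prime in $(y,y^{601}]$ and an $\ell^{601}$-smooth integer. Such cofactors have reciprocal sum $e^\gamma\ell+O(\log\ell)$. Thus $R(\mc{E}\cap I)\le\Delta(e^\gamma\ell+O(\log\ell))$.

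If $ps\in I$ and $s\le e^{\sqrt y}$, then $H((1-2\ell^{-2})y)\mid H_p\mid H(y)$. Hence \eqref{eq:sigmaH} and \eqref{eq:fibres} give $R(\mc{F}\cap I)=\Delta(e^\gamma\ell+O(\ell^{-2}))$.

Finally $\Pi(T,T')=\Delta(e^\gamma\ell+O(1/y))$. Partition $[M,N]$ into intervals with ratio between $3$ and $9$, and sum. Intervals with bounded $T$ contribute $O(1)$, and they occur only when $\eta\ge1$.
\end{proof}

\subsection{Remaining preliminaries}

Both of our other constructions rest on the following observation.

\begin{fact}\label{fact:coprime}
If $A_1,\dots,A_k$ are finite sets with $R(A_i)<1$, and the integers $Q(A_i)$ are pairwise coprime, then $\bigcup_iA_i$ is free.
\end{fact}
\begin{proof}
If fractions with pairwise coprime denominators sum to an integer, then each is an integer.
\end{proof}

The next lemma glues complete sets together.

\begin{lemma}\label{lem:glue}
Let $B_1,B_2$ be disjoint, with $B_i$ being $\theta_i$-complete. Suppose that $g$ divides both $Q(B_1)$ and $Q(B_2)$, and that $R(B_i)\ge2\theta_i+1/g$ for $i=1,2$. Then $B_1\cup B_2$ is $(\theta_1+\theta_2+1/g)$-complete.
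\end{lemma}
\begin{proof}
Let $I_i$ be the real interval $[\theta_i,R(B_i)-\theta_i]$. Take $x\in Q(B_1\cup B_2)^{-1}\mb{Z}$ which lies in $I_1+I_2$ at distance at least $1/g$ from both endpoints. We can write $x=x_1+x_2$ with $x_i\in Q(B_i)^{-1}\mb{Z}$, and we may move any multiple of $1/g$ from $x_2$ to $x_1$. The interval $I_1\cap(x-I_2)$ has length at least $1/g$, so we can arrange that $x_1\in I_1$ and $x_2\in I_2$.
\end{proof}

Lastly, we need to find expanders in dense graphs.

\begin{lemma}\label{lem:expander}
Let $0<\delta\le1/3$, and consider a bipartite graph on $\mc{U}\sqcup\mc{M}$ with at least $\delta|\mc{U}||\mc{M}|$ edges. For a set $S$ of vertices, put $\nu(S)=|S\cap\mc{U}|/|\mc{U}|+|S\cap\mc{M}|/|\mc{M}|$. There is a set $S$ whose induced edge set $B$ has the following properties.
\begin{enumerate}
\item $|B|\ge\delta^5|\mc{U}||\mc{M}|$.
\item In $B$, the vertices of $S\cap\mc{U}$ have degree at least $\delta^3|\mc{M}|$, and those of $S\cap\mc{M}$ have degree at least $\delta^3|\mc{U}|$.
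\item If $S$ is colored so that at most $\beta|B|$ edges join different colors, then some color class $S'$ has $\nu(S\setminus S')\le4\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d(S)$ be the number of edges inside $S$ divided by $|\mc{U}||\mc{M}|$. Choose a nonempty $S$ maximizing $\rho=d(S)/\nu(S)^{3/2}$. The full vertex set shows that $\rho\ge\delta/3$. Since $d(S)\le\nu(S)^2/4$, we get $\nu(S)^{1/2}\ge4\rho\ge\delta$. Thus $d(S)\ge\delta^4/3$, which proves (1).

By maximality, deleting a vertex of weight $t$ lowers $d(S)$ by at least
\[\rho\big(\nu(S)^{3/2}-(\nu(S)-t)^{3/2}\big)\ge\rho\,\nu(S)^{1/2}t\ge\delta^3t.\]
This is (2). For (3), let $S_i$ be the color classes, and let the heaviest have weight $(1-\alpha)\nu(S)$. Then
\[(1-\beta)d(S)\le\sum_id(S_i)\le\rho\sum_i\nu(S_i)^{3/2}\le(1-\alpha)^{1/2}d(S).\]
Hence $\alpha\le2\beta$, and (3) follows because $\nu(S)\le2$.
\end{proof}

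\section{Proof of simplified main proposition}\label{sec:box}

We first treat a single scale. In this section $X$ is sufficiently large, $y=\log X$, $\ell=\log y$, and $U,Y,Z$ are powers of two. A \emph{box} is a pair $(\mc{U},\mc{M})$, with parameters $\delta$ and $W$, of one of two types.
\begin{itemize}
\item \emph{Type I.} Here $\delta=y^{-5}$ and $W=Y$. The set $\mc{U}$ consists of all integers in $[U,2U)$, and $\mc{M}$ of all primes in $[Y,2Y)$.
\item \emph{Type II.} Here $\delta=\ell^{-5}$ and $W=YZ$, where $\delta^{-100}\le Z\le Y\le y^{600}$. The set $\mc{U}$ consists of all $u\in[U,2U)$ with $P_2(u)\le y^{600}$. The set $\mc{M}$ consists of all products $rv$ of primes $r>v$ with $r\in[Y,2Y)$ and $v\in[Z,2Z)$.
\end{itemize}
For both types we require
\begin{equation}\label{eq:box}
Y\ge y\delta^{-100},\qquad U\ge\max(X^{0.4},Y\delta^{-100}),\qquad UW\le X^2.
\end{equation}
Since $\mc{U}$ contains all primes in $[U,2U)$, in both types we have
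\begin{equation}\label{eq:box-sizes}
\mc{M}\subseteq[W,4W),\qquad|\mc{M}|\ge\delta W,\qquad|\mc{U}|\gg U/y,\qquad|\mc{U}|\ge\max(X^{1/3},Y\delta^{-100}).
\end{equation}
Each prime is the largest prime factor of at most $W/Y$ elements of $\mc{M}$. A nonzero integer of absolute value at most $X^3$ has at most $5y$ prime factors, and hence at most $5yW/Y$ divisors in $\mc{M}$.

A \emph{graph in the box} is a set of coprime pairs $(u,m)\in\mc{U}\times\mc{M}$ whose products $um$ are distinct and less than $X^2$. We identify each edge $(u,m)$ with the integer $um$, which lies in $[UW,8UW)$.

\begin{proposition}\label{prop:box}
Every graph in a box with at least $\delta|\mc{U}||\mc{M}|$ edges has a subset $B$ which is $\delta R(B)$-complete, such that $R(B)\ge\delta^7/y$ and at least $\delta^4Y$ primes in $[Y,2Y)$ divide $Q(B)$.
\end{proposition}

The proof uses two lemmas. The first says that the inverses of a dense subset of $\mc{M}$ are well spread modulo $u$. Its Type II case is what lets us reach $P_2(n)=(\log n)^{1+o(1)}$.

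\begin{lemma}\label{lem:spread}
Let $u\in\mc{U}$, and let $\mc{N}\subseteq\mc{M}$ consist of at least $\delta^4W$ integers coprime to $u$. If $u\nmid a$, then
\[\sum_{m\in\mc{N}}\|a\bar m/u\|^2\ge y\delta^{-2}.\]
\end{lemma}
\begin{proof}
Suppose not, and put $K=6\delta^{-3}\sqrt{yW}$, so that $1\le K\le W$. Let $\mc{H}$ be the set of integers $b\equiv a\pmod u$ with $|b|\le uK$. It has at most $3K$ elements, all nonzero and of absolute value at most $X^3$.

Each $m\in\mc{N}$ has a multiple congruent to $a$ modulo $u$ of absolute value $um\|a\bar m/u\|$. At least half of the $m\in\mc{N}$ satisfy $\|a\bar m/u\|^2\le2y\delta^{-6}/W$. Therefore at least $\delta^4W/2$ elements of $\mc{N}$ divide an element of $\mc{H}$.

In Type I, the number of such elements is at most $15yK\le90y\delta^{47}W$ by \eqref{eq:box}. This is a contradiction.

In Type II, let $V_b$ be the set of primes $v\in[Z,2Z)$ with $v\mid b$ and $v\nmid u$. For distinct $b,b'\in\mc{H}$, every prime in $V_b\cap V_{b'}$ divides the nonzero integer $(b-b')/u$. Thus $|V_b\cap V_{b'}|\le\log_2(2W)\le\delta^{-1}$. Call $b$ \emph{heavy} if $|V_b|\ge\delta^{-1}\sqrt Z$. Let $I$ be the sum of $|V_b|$ over the heavy $b\in\mc{H}$, and let $t\le\delta I/\sqrt Z$ be their number. By Cauchy--Schwarz,
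\[I^2\le Z\sum_{b,b'\text{ heavy}}|V_b\cap V_{b'}|\le Z(I+t^2\delta^{-1})\le ZI+\delta I^2.\]
Hence $I\le2Z$. So at most $5yI\le10\delta^{100}W$ elements $rv\in\mc{N}$ divide a heavy $b$.

On the other hand, a prime $r\in[Y,2Y)$ with $r\nmid u$ divides at most $1+2K/Y$ elements of $\mc{H}$. The number of $rv\in\mc{N}$ dividing some $b\in\mc{H}$ which is not heavy is therefore at most
\[(Y+2K)\delta^{-1}\sqrt Z=\frac{W}{\delta\sqrt Z}+12\delta^{-4}W\sqrt{y/Y}\le13\delta^{46}W.\]
The two counts add up to less than $\delta^4W/2$, which is again a contradiction.
\end{proof}

For the rest of the section, fix a graph as in Proposition~\ref{prop:box}, and take $S$ and $B$ from Lemma~\ref{lem:expander}. All vertices below lie in $S$ and all edges lie in $B$. Define
\[Q_0=Q(S\cap\mc{M}),\qquad\Phi_u(h)=\sum_{m:\,(u,m)\in B}\Big\|\frac{h}{um}\Big\|^2,\qquad\Phi(h)=\sum_u\Phi_u(h).\]
The integer $Q_0$ is squarefree and $2Y$-smooth, so $Q_0\le16^Y$. The second lemma describes the frequencies at which $\Phi$ is small.

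\begin{lemma}\label{lem:rigid}
If $h\in\mb{Z}$ and $\Phi(h)\le Y\delta^{-2}$, then there is an integer $c\equiv h\pmod{Q_0}$ with
\begin{equation}\label{eq:c-small}
|B|\Big(\frac{c}{UW}\Big)^2\le128Y\delta^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\Sigma=|\mc{U}||\mc{M}|$. Label each edge $n$ by the integer $h_n\in(-n/2,n/2]$ congruent to $h$ modulo $n$. For a vertex $z$, let $c(z)$ be a most frequent label on the edges at $z$, and let $b(z)$ count the edges at $z$ with another label. Then $c(z)\equiv h\pmod z$. Also, at least $\deg(z)b(z)$ ordered pairs of edges at $z$ have different labels.

\textbf{Agreement at vertices of $\mc{M}$:} Define $\kappa>0$ by $\kappa^2=Y\delta^{-32}/\Sigma$, and call an edge $n$ \emph{short} if $|h_n|\le\kappa n$. All but at most $\delta^{30}\Sigma$ edges are short. The short edges at $u$ have labels which are congruent modulo $u$ and at most $4\kappa Wu$ in absolute value. They therefore carry at most $K=1+8\kappa W$ different labels.

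If $um$ and $u'm$ are short edges with different labels, then $m$ divides the nonzero integer $h_{um}-h_{u'm}$. For fixed $u,u'$, the number of such $m$ is thus at most
\[K^2\cdot5yW/Y\le\delta^{30}|\mc{M}|.\]
To check this inequality, note that $(\kappa W)^2\le\delta^{-33}YW/|\mc{U}|$. By \eqref{eq:box} and \eqref{eq:box-sizes}, this gives $K^2\ll\delta^{67}Y$ in Type I and $K\le2$ in Type II.

Including the edges which are not short, there are at most $3\delta^{30}|\mc{U}|\Sigma$ triples $(u,u',m)$ with $h_{um}\ne h_{u'm}$. The minimum degree condition now gives $\sum_mb(m)\le3\delta^{27}\Sigma$.

\textbf{Agreement at vertices of $\mc{U}$:} Consider the triples $(m,m',u)$ with $h_{um}\ne h_{um'}$. At most $6\delta^{27}|\mc{M}|\Sigma$ of them have $h_{um}\ne c(m)$ or $h_{um'}\ne c(m')$. In the others, $u$ divides the nonzero integer $c(m)-c(m')$, so there are at most $|\mc{M}|^2X^{o(1)}$ of them. As $|\mc{U}|\ge X^{1/3}$, the total is at most $7\delta^{27}|\mc{M}|\Sigma$. Hence $\sum_ub(u)\le7\delta^{24}\Sigma$.

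It follows that $c(u)=h_{um}=c(m)$ for all but at most $8\delta^{24}\Sigma\le\delta^{18}|B|$ edges. By Lemma~\ref{lem:expander}(3), there is an integer $c$ such that $c(z)=c$ outside a set of vertices of weight at most $4\delta^{18}$. These vertices meet at most $4\delta^{18}\Sigma\le4\delta^{13}|B|$ edges. So at least half of the edges have label $c$. Each of them contributes at least $c^2/(8UW)^2$ to $\Phi(h)$, which proves \eqref{eq:c-small}. In particular,
\begin{equation}\label{eq:shifted}
\Phi(h-c)\le2\Phi(h)+2\Phi(c)\ll Y\delta^{-2}.
\end{equation}

\textbf{Removing the exceptions in $\mc{M}$:} Suppose that some $m\in S\cap\mc{M}$ does not divide $h-c$. At least $\delta^3|\mc{U}|/2$ neighbors $u$ of $m$ have $c(u)=c$, and hence divide $h-c$. For each of them,
\[\Big\|\frac{h-c}{um}\Big\|=\Big\|\frac{(h-c)\bar u}{m}\Big\|\ge\frac1m.\]
In Type II this gives $\Phi(h-c)\gg\delta^3X^{1/3}W^{-2}$, contradicting \eqref{eq:shifted}.

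In Type I the modulus $m$ is prime, and each residue class modulo $m$ contains at most $2U/Y$ elements of $\mc{U}$. At most $4\delta^4Y$ nonzero classes satisfy $\|(h-c)\bar u/m\|\le\delta^4$, and these contain at most $8\delta^4U$ neighbors. The remaining neighbors give $\Phi(h-c)\ge\delta^{11}U/4\ge\delta^{-89}Y/4$, which also contradicts \eqref{eq:shifted}. Thus $Q_0\mid h-c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:box}]
By Lemma~\ref{lem:expander} and \eqref{eq:box-sizes}, we have $R(B)\ge|B|/(8UW)\ge\delta^7/y$ and $|B|\ge X^{1/4}$. Also $|S\cap\mc{M}|\ge\delta^4W$, so at least $\delta^4Y$ primes in $[Y,2Y)$ divide $Q=Q(B)$. It remains to prove completeness.

Let $x\in Q^{-1}\mb{Z}$ be such that $\tau=x/R(B)$ lies in $[\delta,1-\delta]$. Form $B'$ by keeping each element of $B$ independently with probability $\tau$. By orthogonality,
\[\mb{P}[R(B')-x\in\mb{Z}]=\frac1Q\sum_{-Q/2<h\le Q/2}f(h),\qquad f(h)=\prod_{n\in B}e(-\tau h/n)\big(1-\tau+\tau e(h/n)\big).\]
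Since $R(B)\le R(\mc{U})R(\mc{M})<1$, it suffices to show that the sum is nonzero. The inequality $1-\cos2\pi t\ge8\|t\|^2$ gives $|1-\tau+\tau e(t)|^2\le1-16\tau(1-\tau)\|t\|^2$. Therefore
\begin{equation}\label{eq:decay}
|f(h)|\le e^{-4\delta\Phi(h)}.
\end{equation}

\textbf{Major arc:} Consider $|h|\le UW/2$. These $h$ all occur in the sum, since $Q\ge2UW$. If $|h|\le UW|B|^{-2/5}$, then the factor of $f(h)$ at $n$ has real part $1-o(1)$ and imaginary part $O(|h/n|^3)$. So $f(h)$ has argument $O(|B|^{-1/5})$, and its real part is positive. The other $h$ in the major arc have $\Phi(h)\ge|B|^{1/5}/64$, and contribute $o(1)$ in total by \eqref{eq:decay}. As $f(0)=1$, the major arc contributes at least $1-o(1)$ to the real part of the sum.

\textbf{Minor arcs, one class modulo $Q_0$:} Call a vertex $u$ \emph{bad} for $h$ if $\Phi_u(h)\ge y\delta^{-2}/4$. In that case $e^{-2\delta\Phi_u(h)}\le X^{-10}$.

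Restrict $h$ to one class modulo $Q_0$. Since the two ends of each edge are coprime, $\Phi_u(h)$ then depends only on $h$ modulo $u$. If $h,h'$ lie in the class and $u\nmid h-h'$, then Lemma~\ref{lem:spread} gives
\[2\Phi_u(h)+2\Phi_u(h')\ge\Phi_u(h-h')=\sum_{m:\,(u,m)\in B}\Big\|\frac{(h-h')\bar m}{u}\Big\|^2\ge y\delta^{-2}.\]
So, within the class, at most one residue of $h$ modulo $u$ fails to make $u$ bad.

The class and the residues modulo all the $u$ determine $h$ modulo $Q$. Hence the sum of $e^{-2\delta\Phi(h)}$ over the class is at most $\prod_u(1+uX^{-10})\le2$. The part of this sum coming from those $h$ with at least one bad vertex is at most
\begin{equation}\label{eq:bad}
\prod_u(1+uX^{-10})-1\le2X^{-6}.
\end{equation}

\textbf{Minor arcs, summing over the classes:} By \eqref{eq:decay}, the frequencies with $\Phi(h)>Y\delta^{-2}$ contribute at most $2Q_0e^{-2Y/\delta}=o(1)$.

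Now let $h$ lie outside the major arc with $\Phi(h)\le Y\delta^{-2}$, and take $c$ from Lemma~\ref{lem:rigid}. By \eqref{eq:c-small} and \eqref{eq:box-sizes}, we have $(c/(UW))^2\le128\delta^{93}/|\mc{M}|$. Thus $c$ lies in the major arc, and $\Phi_u(c)\le1$ for every $u$. Since $h\equiv c\pmod{Q_0}$ but $h\not\equiv c\pmod Q$, some $u$ does not divide $h-c$. This $u$ is not bad for $c$, so it is bad for $h$. There are $O(X^2)$ possible values of $c$, so by \eqref{eq:bad} these $h$ contribute $O(X^{-4})$.

The full sum therefore has real part at least $1-o(1)$, as required.
\end{proof}

\section{Proof of main proposition}\label{sec:structure}

We first cover almost all of an arbitrary set by complete sets.

\begin{lemma}\label{lem:cover}
Let $X$ be large, $\ell=\log\log X$, and $A\subseteq[X,X^2)\setminus\mc{E}$. There are disjoint nonempty sets $B_i\subseteq A$ and numbers $\theta_i\ge0$ such that:
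\begin{itemize}
\item $R(A\setminus\bigcup_iB_i)\le\ell^{-2}$ and $\sum_i\theta_i\le\ell^{-2}$;
\item $B_i$ is $\theta_i$-complete and $\theta_i\le R(B_i)/\ell$;
\item every $n\in B_i$ has $P_1(n)>P_2(n)\ge\ell/R(B_i)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $y=\log X$. Say that $n\in A$ has Type I if $P_2(n)>y^{600}$, and Type II otherwise. By the definition of $\mc{E}$, an element of Type II has $P_2(n)>y\ell^{600}$ and $P_3(n)>\ell^{600}$. We discard three sets in turn.
\begin{itemize}
\item The $n$ with $P_2(n)^2\mid n$. Their reciprocal sum is $\ll y\sum_{p>y\ell^{600}}p^{-2}\ll\ell^{-600}$.
\item The remaining $n$ of Type II with $P_3(n)^2\mid n$. These have the form $pv^2s$, where $p\le X^2$, $v>\ell^{600}$ and $s$ is $y^{600}$-smooth. Their reciprocal sum is $\ll\ell^{-598}$.
\item The $n$ of Type I with $n<4y^{500}P_2(n)^2$. These have the form $prs$, where $X^{1/3}\le r\le X$, $r\le p<4y^{500}r$ and $s<4y^{500}$. Their reciprocal sum is $\ll\ell^2/y$.
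\end{itemize}

Write each remaining $n$ as $um$, where $m=P_2(n)$ in Type I and $m=P_2(n)P_3(n)$ in Type II. Then $u$ and $m$ are coprime. Let $U$, $Y$ and (in Type II) $Z$ be the largest powers of two not exceeding $u$, $P_2(n)$ and $P_3(n)$ respectively. These satisfy \eqref{eq:box} and define a box of the same type as $n$ which contains $(u,m)$. We have thus divided the remaining elements into graphs in boxes.

The \emph{volume} $|\mc{U}||\mc{M}|/(UW)$ of a box is at most $8R(\mc{U})R(\mc{M})$. The volumes therefore sum to $O(y\ell)$ over the boxes of Type I, and to $O(\ell^2(\log\ell)^2)$ over those of Type II. Hence
\begin{equation}\label{eq:volume}
\sum_{\text{boxes}}\delta\,\frac{|\mc{U}||\mc{M}|}{UW}=o(\ell^{-2}).
\end{equation}
In each box, repeatedly remove a set given by Proposition~\ref{prop:box} until fewer than $\delta|\mc{U}||\mc{M}|$ edges remain. Call the removed sets \emph{pieces}. By \eqref{eq:volume}, the leftover edges have reciprocal sum $o(\ell^{-2})$.

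Now fix the type and the value of $Y$. Suppose that the unused pieces with these parameters have total reciprocal sum at least $\delta$. By averaging, some prime $r\in[Y,2Y)$ divides $Q(B)$ for a collection of these pieces $B$ with total reciprocal sum at least $\delta^5$. Let the next set $B_i$ be the union of this collection. Each piece has $1/r\le\delta^{100}/y\le\delta R(B)$. Adding the pieces one at a time, using Lemma~\ref{lem:glue} with $g=r$, shows that $B_i$ is $\theta_i$-complete with $\theta_i=2\delta R(B_i)$. Every $n\in B_i$ has $P_2(n)\ge\delta^{-100}\ge\ell/R(B_i)^2$.

Repeat this for as long as possible. There are $O(y)$ values of $Y$ in Type I and $O(\ell)$ in Type II, so the pieces left unused have total reciprocal sum $O(\ell^{-4})$. Finally, $\sum_i\theta_i=o(\ell^{-2})$ by \eqref{eq:volume}.
\end{proof}

Fix $\eps\in(0,1/100]$. For a finite nonempty set $B$, define
\[\mc{P}(B)=\Big\{p:\ p\mid Q(B),\ p\ge\frac{1}{\eps R(B)^2}\Big\}.\]
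Note that $B\subseteq B'$ implies $\mc{P}(B)\subseteq\mc{P}(B')$. The main proposition gives two partitions of a free set. The coarser one suffices for Theorems~\ref{thm:interval} and~\ref{thm:staircase}. The finer one is needed for the bounded error in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:main}
There is $M_0=M_0(\eps)$ with the following property. Let $A\subseteq[M_0,\infty)\setminus\mc{E}$ be finite and free. After deleting elements of reciprocal sum at most $\eps$, the set $A$ has partitions $\mc{B}$ and $\mc{D}$, with $\mc{B}$ refining $\mc{D}$, such that:
\begin{enumerate}
\item if $B$ is a part of either partition, then each $n\in B$ has two distinct prime factors in $\mc{P}(B)$;
\item every $D\in\mc{D}$ has $R(D)\le1+6\eps$, and the sets $\mc{P}(D)$ for $D\in\mc{D}$ are pairwise disjoint;
\item $|\mc{P}(B)\cap\mc{P}(B')|\le2$ for distinct $B,B'\in\mc{B}$;
\item every $B\in\mc{B}$ is $\theta_B$-complete, where $\theta_B\ge0$ and $\sum_{B\in\mc{B}}\theta_B\le1$.
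\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:cover} with $X=M_0^{2^k}$ for $k\ge0$. If $M_0$ is large, the corresponding values of $\ell$ satisfy $\ell\ge1/\eps$ and $\sum\ell^{-2}\le\eps$. Delete the uncovered elements. We obtain a partition into sets $B_i$ satisfying (1), and this property is preserved when parts are merged. For a union $B$ of these sets, put
\[\theta_0(B)=\sum_{B_i\subseteq B}\theta_i\le\eps\min(1,R(B)),\qquad\rho(B)=\min\mc{P}(B).\]

We merge parts in two stages. In the first stage, we merge two parts $B,B'$ whenever $\mc{P}(B)\cap\mc{P}(B')$ contains three primes. When no such pair remains, the partition is $\mc{B}$, and (3) holds. In the second stage, we merge $B,B'$ whenever $\mc{P}(B)\cap\mc{P}(B')$ is nonempty. The final partition is $\mc{D}$, and its sets $\mc{P}(D)$ are disjoint.

We claim that every part $B$ which occurs has $R(B)\le1+6\eps$ and is $\theta(B)$-complete, where
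\[\theta(B)=\begin{cases}\theta_0(B)+\eps R(B)^2/\rho(B)^2&\text{in the first stage,}\\\theta_0(B)+\eps R(B)^2&\text{in the second stage.}\end{cases}\]
This holds initially by \eqref{eq:free-complete}. Suppose that we merge $B$ and $B'$. Every $p\in\mc{P}(B)\cap\mc{P}(B')$ satisfies
\[1/p\le\eps R(B)R(B'),\qquad p\ge\rho(B\cup B').\]
Let $g$ be the product of three such primes in the first stage, and one such prime in the second. By induction $2\theta(B)+1/g\le6\eps R(B)\le R(B)$, and likewise for $B'$. So Lemma~\ref{lem:glue} applies. Since $\rho(B\cup B')\le\min(\rho(B),\rho(B'))$, the two displayed inequalities give $\theta(B)+\theta(B')+1/g\le\theta(B\cup B')$ in either stage. Moreover $R(B\cup B')\le2.2$, so $\theta(B\cup B')\le6\eps$. Now \eqref{eq:free-complete} gives $R(B\cup B')\le1+6\eps$. This proves the claim, and with it (2).

For (4), let $\theta_B$ be the value of $\theta(B)$ from the first stage. If $B\subseteq D$ then $\rho(B)\ge\rho(D)$, and the primes $\rho(D)$ for $D\in\mc{D}$ are distinct. Hence
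\[\sum_{B\in\mc{B}}\theta_B\le\eps+\eps\sum_{D\in\mc{D}}\frac{R(D)^2}{\rho(D)^2}\le\eps+2\eps\sum_p\frac1{p^2}\le1.\qedhere\]
\end{proof}

The following lemma bounds a part in terms of the primes that it uses.

\begin{lemma}\label{lem:cost}
Let $B$ be a part of $\mc{B}$ or $\mc{D}$. Put $\mu=R(B)$ and $x=w(\mc{P}(B))$, and let $s$ be the largest divisor of $Q(B)$ with no prime factor in $\mc{P}(B)$. Then
\[\mu\le\frac{\sigma(s)}{s}(e^x-1-x)\qquad\text{and}\qquad x\gg\mu^{2/3}.\]
\end{lemma}
\begin{proof}
Each $n\in B$ is a divisor of $s$ times an element of $\gen{\mc{P}(B)}$ with at least two distinct prime factors. The latter elements have reciprocal sum $e^x-1-\sum_{p\in\mc{P}(B)}\frac1{p-1}\le e^x-1-x$. This proves the first bound.

The second bound is trivial if $x\ge1$. All prime factors of $s$ are less than $1/(\eps\mu^2)$, so $\sigma(s)/s\ll\log(2/\mu)$. For $x<1$ the first bound therefore gives $\mu\ll x^2\log(2/\mu)$, which suffices.
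\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:stability}}\label{sec:thm-main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Upper bound:} Let $A\subseteq[1,N]$ be free. Apply Proposition~\ref{prop:main} with $\eps=1/100$ to $A\setminus(\mc{E}\cup[1,M_0))$. It suffices to show that $\sum_{B\in\mc{B}}R(B)\le L/\xi+O(1)$. For $B\in\mc{B}$, let $\mu,x,s$ be as in Lemma~\ref{lem:cost}. We claim that all but $O(1)$ parts satisfy
\begin{equation}\label{eq:efficiency}
x\ge1.25\mu\quad\text{if }\mu\le0.6,\qquad\qquad x\ge\xi\min(\mu,1)\quad\text{if }\mu>0.6.
\end{equation}

By Lemma~\ref{lem:cost}, this holds whenever $\mu\le\mu_0$, for a suitable absolute constant $\mu_0\in(0,0.6)$. Put $T=200\mu_0^{-3}$. At most $T$ parts have $\theta_B>1/T$.

Consider any other part with $\mu>\mu_0$ and $s\mu\ge1.1$. The prime factors of $s$ are less than $100\mu_0^{-2}$, so $s$ has a divisor $d$ with $1.1/\mu\le d\le T$. Then $\theta_B\le1/d\le\mu-\theta_B$, so $B$ has a subset with reciprocal sum $1/d$. As $A$ is free, each $d$ arises from fewer than $d$ parts. Thus, with at most $T+T^2$ exceptions, every part with $\mu>\mu_0$ has $s\mu<1.1$.

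Take such a part, and suppose first that $\mu\le0.6$. Since $\sigma(s)/s\le(s+1)/2\le3s/4$ for $s\ge2$, we have $\mu\sigma(s)/s\le0.825$ whether or not $s=1$. If $x\ge1$ then \eqref{eq:efficiency} is clear. If $x<1$ then $e^x-1-x\le0.72x^2$, so Lemma~\ref{lem:cost} gives $\mu^2\le0.6x^2$. Again \eqref{eq:efficiency} follows.

If instead $\mu>0.6$, then $s=1$ and $\mu\le e^x-1-x$. By convexity, $e^x-1-x\le x/\xi$ for $0\le x\le\xi$. This completes the proof of \eqref{eq:efficiency}.

It remains to account for shared primes. Order the parts of $\mc{B}$ by decreasing reciprocal sum. Let $x'$ be the value of $w$ on the set of primes in $\mc{P}(B)$ which lie in no earlier $\mc{P}(B')$. By Proposition~\ref{prop:main}(2), if $\mc{P}(B')$ meets $\mc{P}(B)$, then $B$ and $B'$ lie in the same part of $\mc{D}$, and that part has reciprocal sum at most $1.06$. So there are at most $1.06/\mu$ such earlier parts $B'$, and none if $\mu>0.6$. Each shares at most two primes with $\mc{P}(B)$, and each such prime has $\log\frac p{p-1}\le2/p\le\mu^2/50$. Therefore $x'\ge x-0.05\mu$ always, and $x'=x$ if $\mu>0.6$.

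Since $\xi<1.2$, \eqref{eq:efficiency} now gives $x'\ge\xi\min(\mu,1)$. Also $\mu\le\min(\mu,1)+\theta_B$ by \eqref{eq:free-complete}. The exceptional parts contribute $O(1)$, so summing gives
\[\sum_{B\in\mc{B}}R(B)\le\frac1\xi\sum_{p\mid Q(A)}\log\frac p{p-1}+O(1)\le\frac L\xi+O(1).\]

\textbf{Lower bound:} For a finite set of primes $\mc{P}$, let $A(\mc{P})$ be the set of elements of $\gen{\mc{P}}$ with at least two distinct prime factors. If $x=w(\mc{P})$, then
\[R(A(\mc{P}))=e^x-1-x+O(1/\min\mc{P}).\]
Split the primes into consecutive blocks $\mc{P}_1,\mc{P}_2,\dots$, taking each block as long as possible subject to $R(A(\mc{P}_i))<1$. Let $t_i=\min\mc{P}_i$. By maximality,
\[w(\mc{P}_i)=\xi+O(1/t_i),\qquad R(A(\mc{P}_i))=1-O(1/t_i).\]
Thus $\log\log t_{i+1}-\log\log t_i=\xi+O(1/\log t_i)$. It follows that $t_i$ grows doubly exponentially, and then that $\log\log t_i=i\xi+O(1)$.

Let $A$ be the union of the sets $(A(\mc{P}_i)\cap[1,N])\setminus\mc{E}$ over the $L/\xi+O(1)$ indices with $t_{i+1}\le N$. It is free by Fact~\ref{fact:coprime}. By \eqref{eq:euler},
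\[\sum_{n\in A(\mc{P}_i)}\frac{\log n}{n}\ll\log t_{i+1}.\]
So the elements of $A(\mc{P}_i)$ exceeding $N$ have reciprocal sum $\ll\log t_{i+1}/\log N$. Its elements $n\ge16$ which lie in $\mc{E}$ satisfy $t_i\le P_2(n)\le(\log n)^{601}$, so they have reciprocal sum $\ll t_i^{-1/601}\log t_{i+1}$. All these losses sum to $O(1)$, and hence $R(A)\ge L/\xi-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
The set $\mc{F}$ is free by Lemma~\ref{lem:F-free}. Since $\mc{F}\subseteq\mc{E}$, Lemma~\ref{lem:sizes} with $M=3$ gives
\[R(\mc{F}\cap[1,N])=\frac{e^\gamma}{2}L^2+O(1),\qquad R((\mc{E}\setminus\mc{F})\cap[1,N])\ll L\log L.\]
A free set $A\subseteq[1,N]$ has $R(A\setminus\mc{E})\ll L$ by Theorem~\ref{thm:main}. Both remaining assertions follow.
\end{proof}

\section{Proof of Theorems~\ref{thm:interval} and~\ref{thm:staircase}}\label{sec:interval}

In this section $N$ is large and $K=N/M\ge3$. If $\eta\le1/10$, then
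\[M\ge N^{0.9},\qquad\eta\asymp\frac{\log K}{\log N},\qquad\eta\ge\frac1{\log N}.\]
We begin with the construction.

\begin{lemma}\label{lem:construct}
There is an absolute constant $C$ with the following property. Suppose that $\eta\le1/10$, and that $1\le J\le J'\le L^2$ are integers with $\eta(\log N)^{1/J}\ge CJ'$. Then
\[\lambda(M,N)\ge J(1-1/M)+(1-J/J')R(\mc{F}\cap[M,N]).\]
\end{lemma}
\begin{proof}
Distribute the primes up to $N^{1/10}$ cyclically, in increasing order, into classes $\mc{P}_1,\dots,\mc{P}_J$. In the same way, distribute the primes exceeding $N^{1/4}$ into classes $\mc{P}'_1,\dots,\mc{P}'_{J'}$. In either distribution, the reciprocal sums of two classes over an interval $[a,b]$ differ by at most $1/a$.

Every $ps\in\mc{F}\cap[M,N]$ has $s<p$, and $s$ is $(\log N)$-smooth. So it has exactly one prime factor exceeding $N^{1/4}$, namely $p$. Let $F$ be the set of these elements for which $p\notin\mc{P}'_1\cup\dots\cup\mc{P}'_J$. After relabeling the classes $\mc{P}'_i$, we may assume that $R(F)\ge(1-J/J')R(\mc{F}\cap[M,N])$.

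Let $i\le J$. We have $w(\mc{P}_i)\ge L/J-O(1)$ and $\sum_{p\in\mc{P}_i}\frac{\log p}{p-1}\le\frac18\log N$. By \eqref{eq:euler} and Markov's inequality, the integers $m\in\gen{\mc{P}_i}$ with $m\le N^{1/4}$ have reciprocal sum at least $e^{w(\mc{P}_i)}/2\gg(\log N)^{1/J}$. For each such $m$, the primes in $[M/m,N/m]$ have reciprocal sum at least $\eta-O((\log N)^{-2})$. Those in $\mc{P}'_i$ therefore have reciprocal sum at least $\eta/(2J')$. If $C$ is large, the resulting products $mp$ have reciprocal sum greater than $1$. Delete them one at a time to obtain $A_i\subseteq[M,N]$ with $1-1/M\le R(A_i)<1$.

The sets $F,A_1,\dots,A_J$ are disjoint. By Lemma~\ref{lem:F-free}, a subset of their union with reciprocal sum $1$ cannot meet $F$. The union is therefore free by Fact~\ref{fact:coprime}.
\end{proof}

The upper bounds come from the following consequence of Proposition~\ref{prop:main}.

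\begin{lemma}\label{lem:short}
Fix $\eps\in(0,1/100]$. Suppose that $N$ is large in terms of $\eps$, that $\eta\le1/10$, and that $\log K\ge(\log N)^{1/3}$. Let $A\subseteq[M,N]\setminus\mc{E}$ be free. Then there are numbers $\mu_i\in[L^{-4},1+6\eps]$ and $x_i\ge0$, for $1\le i\le k$, such that
\[R(A)\le\sum_i\mu_i+2\eps,\qquad\sum_ix_i\le L+O(1).\]
Furthermore, writing $g_i=e^{x_i}\log(2/\mu_i)$, we have
\[\frac{\mu_i}{g_i}\ll\eta\quad\text{for each }i,\qquad\sum_i\frac{\mu_i}{g_i}\ll\eta\log(1/\eta).\]
\end{lemma}
\begin{proof}
Discard the elements having an $L^9$-smooth divisor exceeding $N^{0.1}$ or a square divisor exceeding $N^{0.2}$. By Lemma~\ref{lem:rankin}, their reciprocal sum is $o(1)$. Every remaining $n$ satisfies
\begin{equation}\label{eq:log}
\sum_{p\mid n,\ p>L^9}\log p\ge0.6\log N.
\end{equation}

Apply Proposition~\ref{prop:main}. The numbers $w(\mc{P}(D))$ for $D\in\mc{D}$ sum to at most $L+O(1)$. By Lemma~\ref{lem:cost}, the parts with $R(D)<L^{-4}$ therefore have total reciprocal sum $\ll L^{-4/3}\cdot L=o(1)$. Let $D_1,\dots,D_k$ be the other parts; the same lemma gives $k\ll L^4$. Put $\mu_i=R(D_i)$, $\mc{P}_i=\mc{P}(D_i)$ and $x_i=w(\mc{P}_i)$. The first two assertions now hold.

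Let $\mc{Q}_i$ be the set of all primes dividing $Q(D_i)$. The primes in $\mc{Q}_i\setminus\mc{P}_i$ are less than $1/(\eps\mu_i^2)\le L^9$. In particular $R(\gen{\mc{Q}_i})\ll g_i$. By \eqref{eq:log},
\begin{equation}\label{eq:unfold}
\mu_i\log N\ll\sum_{m\in\gen{\mc{Q}_i}}\frac1m\sum_{p\in\mc{P}_i\cap[M/m,N/m]}\frac{\log p}{p}.
\end{equation}
The inner sum is $O(\log K)$, so $\mu_i\ll\eta g_i$.

For the last assertion, split \eqref{eq:unfold} at $m=K$. If $m\le K$, then all primes in the inner sum lie in $[M/K,N]$. If $m>K$, then $\log K\le\sum_{p^a\|m}a\min(\log p,\log K)$, and so
\[\log K\sum_{m\in\gen{\mc{Q}_i},\ m>K}\frac1m\ll g_i\sum_{p\in\mc{Q}_i}\frac{\min(\log p,\log K)}{p}.\]
We conclude that
\[\frac{\mu_i\log N}{g_i}\ll\sum_{p\in\mc{P}_i\cap[M/K,N]}\frac{\log p}{p}+\sum_{p\in\mc{P}_i}\frac{\min(\log p,\log K)}{p}+\log L.\]
The sets $\mc{P}_i$ are disjoint. Summing over $i$, the right side is therefore
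\[\ll\log K+\log K\cdot\log\frac{\log N}{\log K}+L^5\ll\log K\cdot\log(1/\eta).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:staircase}]
The hypotheses give $\eta^j\log N\to\infty$ and $\eta^{j+1}\log N\to0$. Lemma~\ref{lem:construct} with $J=J'=j$ shows that $\lambda(M,N)\ge j-o(1)$.

The upper bound uses only that $\eta^{j+1}\log N\to0$. Decreasing $M$ if necessary, we may assume that $\log K\ge(\log N)^{1/3}$; this preserves the condition. Lemma~\ref{lem:sizes} gives $R(\mc{E}\cap[M,N])\ll\eta L=o(1)$, so it suffices to consider a free set $A\subseteq[M,N]\setminus\mc{E}$.

Lemma~\ref{lem:short} gives $\mu_i^2\ll\eta e^{x_i}$. Hence, for any set $I$ of at most $j+2$ indices,
\[\prod_{i\in I}\mu_i^2\ll\eta^{|I|}\log N.\]
This is impossible when $|I|=j+2$, because $\mu_i\ge L^{-4}$ and $\eta\le(\log N)^{-1/(j+1)}$. So $k\le j+1$. If $k=j+1$, the same inequality shows that $\min_i\mu_i=o(1)$. In all cases $R(A)\le j(1+6\eps)+2\eps+o(1)$, and $\eps$ is arbitrary.
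\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Write $\Lambda=\log(2L/\eta)$ and $\Pi=\Pi(M,N)$. Since $0<\log\log M<L$, we have $\Pi\asymp\eta L$. Lemma~\ref{lem:sizes} therefore gives
\begin{equation}\label{eq:EF}
\Pi-O(1)\le R(\mc{F}\cap[M,N])\le R(\mc{E}\cap[M,N])\le(1+o(1))\Pi.
\end{equation}
Suppose first that $\eta\le1/10$. Then $\Lambda\ge\max(\log L,\log(1/\eta))$. Fix a small $\eps>0$.

\textbf{Lower bound:} Let $J=\lfloor(1-\eps)L/\Lambda\rfloor$ and $J'=J\lceil1/\eps\rceil$. If $J\ge1$, then
\[\eta(\log N)^{1/J}\ge\eta e^{(1+\eps)\Lambda}=2Le^{\eps\Lambda}\ge CJ'\]
for large $N$, so Lemma~\ref{lem:construct} applies. If $J=0$, we use the free set $\mc{F}\cap[M,N]$ alone. In both cases $\lambda(M,N)\ge(1-\eps)(\Pi+L/\Lambda)-O(1)$, with an absolute implied constant.

\textbf{Upper bound:} By \eqref{eq:EF}, it suffices to show that every free $A\subseteq[M,N]\setminus\mc{E}$ satisfies
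\begin{equation}\label{eq:outside}
R(A)\le(1+o(1))L/\Lambda+2.
\end{equation}
If $\log K<(\log N)^{1/3}$, this follows from Theorem~\ref{thm:staircase} with $j=1$ and monotonicity in $M$. Otherwise apply Lemma~\ref{lem:short}. At most $(L+O(1))/((1-\eps)\Lambda)$ indices have $x_i\ge(1-\eps)\Lambda$, and each contributes at most $1+6\eps$. The other indices have $g_i\ll\Lambda e^{(1-\eps)\Lambda}$, so their total contribution is
\[\ll\Lambda e^{(1-\eps)\Lambda}\cdot\eta\log(1/\eta)\le2L\Lambda^2e^{-\eps\Lambda}=o(L/\Lambda).\]
As $\eps$ is arbitrary, \eqref{eq:outside} follows.

\textbf{Long intervals:} Finally suppose that $\eta>1/10$. Then $\eta\Lambda\to\infty$, as one sees by separating the cases $\eta\le\sqrt L$ and $\eta>\sqrt L$. Thus $L/\Lambda=o(\Pi)$. Split $[M,N]$ into $O(\eta)$ intervals, on each of which $\log\log$ increases by between $1/20$ and $1/10$. In each interval, the part of a free set outside $\mc{E}$ has reciprocal sum $O(L/\log L)$. This follows from \eqref{eq:outside} if the endpoints are large, and is trivial otherwise. The total is $O(\eta L/\log L)=o(\Pi)$, so \eqref{eq:EF} gives $\lambda(M,N)=(1+o(1))\Pi$.
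\end{proof}

\end{document}
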